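\documentclass[11pt]{article}

\usepackage{latexsym, amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{df}{Definition}

\def\stop{\hfill$\Box$}
\def\S{\Sigma}
\def\Om{\Omega}
\def\R{\mathbb{R}}
\def\B{\mathcal{B}}
\def\ep{\epsilon}
\def\dv{\mathrm{div}\,}
\def\pf{\noindent {\em{Proof}}: }
\def\vh{\vspace{.3cm}}

\begin{document}

\title{On the Area of Parallel Surfaces of Nonconvex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a connected body in Euclidean space, of any dimension and any topological type, we prove a sharp upper bound for the area of the surface at distance $t$ from the body. It extends the planar inequality of Sz.-Nagy, and for convex bodies it becomes Steiner's formula. In $\R^3$ it involves only the area and the total mean curvature of the boundary. Taking the parallel surfaces as level sets of test functions, we obtain sharp bounds for the exterior Robin eigenvalue, for Hersch's mixed eigenvalue and for the capacity, with no convexity assumption.
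\end{abstract}

\section{Introduction}

Our starting point is a theorem about plane regions.

\vh

\noindent {\bf Theorem} (\cite{Nagy}, \cite{Hartman})
{\em Let $\Om \subset \R^2$ be the compact region bounded by a smooth Jordan curve of length $L$. For almost every $t>0$, the set of points at distance $t$ from $\Om$ has length at most $L + 2\pi t$.}

\vh

Thus Steiner's formula for convex regions survives as an inequality when convexity is dropped. This is the basis of the method of parallels, used for nonconvex plane domains by Payne and Weinberger \cite{PW}, Hersch \cite{Hersch}, and Krej\v{c}i\v{r}\'ik and Lotoreichik \cite{KL}. The higher dimensional versions in \cite{PS}, \cite{KL}, \cite{DP}, \cite{AG} and \cite{GKP} all assume convexity. Zhao \cite{Zhao} recently treated inner parallel sets of a nonconvex domain by first replacing the domain with its minimizing hull.

This leaves the question of whether Steiner's formula survives as an inequality in higher dimensions. We show that it does. In $\R^3$, Theorem \ref{mainthm} below has the following consequence, where $a_+ = \max \{a, 0\}$.

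\begin{cor} \label{maincor}
Let $\Om \subset \R^3$ be a compact connected domain with $C^2$ boundary $\S$, and let $\S_t$ be the set of points at distance $t>0$ from $\Om$. Then
\begin{equation} \label{three}
|\S_t| \leq |\S| + t \int_\S H_+ \, d\mu + 4 \pi t^2 ,
\end{equation}
where $H$ is the mean curvature of $\S$. Equality holds for every convex $\Om$.
\end{cor}

To state the general result we fix some terminology.

\begin{df}
A {\bf body} is a compact connected domain $\Om \subset \R^{n+1}$, $n \geq 2$, with $C^2$ boundary $\S$. Let $d(z) = \mathrm{dist}(z, \Om)$. For $t>0$, the {\bf parallel surface} $\S_t$ is the set $\{ d = t \}$. Its {\bf area} $|\S_t|$ is the perimeter of $\{ d \leq t \}$, which equals $\mathcal{H}^n(\S_t)$ for almost every $t$.
\end{df}

We write $\nu$ for the outward normal of $\Om$ and $\kappa_1, \dots, \kappa_n$ for the principal curvatures, which are positive for a ball. We set $H = \sum \kappa_i$ and $h = H/n$, and denote the area of the unit $n$-sphere by $\omega$.

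\begin{thm} \label{mainthm}
For every body $\Om \subset \R^{n+1}$ and every $t>0$,
\begin{equation} \label{main}
|\S_t| \leq \omega t^n + \int_\S \left[ (1 + t h)_+^n - (t h)_+^n \right] d\mu .
\end{equation}
In particular,
\begin{equation} \label{poly}
|\S_t| \leq |\S| + \sum_{k=1}^{n-1} \binom{n}{k} t^k \int_\S h_+^k \, d\mu + \omega t^n .
\end{equation}
If $n \geq 3$, equality holds in (\ref{main}) for all $t$ exactly when each component of $\S$ is a round sphere.
\end{thm}

As a first application, fix $\alpha>0$ and consider the bottom of the spectrum of the attractive Robin Laplacian outside $\Om$,
$$
\lambda(\Om) = \inf \left\{ \int_{\R^{n+1} \setminus \Om} |\nabla u|^2 - \alpha \int_\S u^2 \, d\mu \ : \ \int_{\R^{n+1} \setminus \Om} u^2 = 1 \right\} .
$$

\begin{cor} \label{robin}
Let $\Om$ be a body with smooth connected boundary, and suppose that
\begin{equation} \label{robinhyp}
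|\S| \geq \omega R^n , \qquad \frac{1}{|\S|} \int_\S h_+^{n-1} \, d\mu \leq R^{1-n} .
\end{equation}
Then $\lambda(\Om) \leq \lambda(B_R)$, where $B_R$ is a closed ball of radius $R$. When $\lambda(B_R)<0$, equality holds only if $\Om$ is such a ball.
\end{cor}

In \cite{KL} this inequality is proved for convex bodies on whose boundary $h^n$ has mean value $R^{-n}$. That condition implies (\ref{robinhyp}).

It is instructive to set (\ref{main}) beside the Heintze--Karcher inequality \cite{HK},
\begin{equation} \label{hk}
|\S_t| \leq \int_\S (1 + t h)_+^n \, d\mu ,
\end{equation}
which is the standard bound for nonconvex bodies. Its leading coefficient $\int_\S h_+^n \, d\mu$ is at least $\omega$, by the Willmore--Chen inequality, and is unbounded even among convex bodies. Theorem \ref{mainthm} replaces this coefficient by $\omega$. Connectedness is necessary for this, as one sees from many tiny balls placed far apart. Thin tubes around a long segment show that powers of $h$ below $n-1$ cannot suffice.

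The closest recent results concern surfaces in $\R^3$. They are the sharp diameter and mean width estimates of Topping \cite{Topping} and Miura \cite{Miura}, and the Minkowski inequality
\begin{equation} \label{mink}
\int_\S |H| \, d\mu \geq \sqrt{16 \pi |\S|} ,
\end{equation}
proved for all closed embedded surfaces by Li and Li \cite{LL}. The mean width estimate is what remains of (\ref{three}) as $t \to \infty$. To our knowledge, no inequality like (\ref{three}) was known for finite $t$. Our proofs do not depend on these papers, and we use (\ref{mink}) only in a remark.

Our applications follow the pattern of the capacity estimate of Bray and Miao \cite{BM}. They applied the method of prescribed level sets to nonconvex surfaces by letting connectedness do the work of convexity. It yields an upper bound on each level set of the weak inverse mean curvature flow, this bound is exact on a model, and the extremal function of the model can then be transplanted. That flow jumps across open sets, so it gives no upper bound for the volume between two levels, and our eigenvalue problems need one. We use the distance function and bring in connectedness in a different way.

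For each point $z$, we follow the components of $\Om \cap B_s(z)$ as $s$ grows. We place a charge $+1$ where a component is born and a charge $-1$ where one is lost, and evaluate their Coulomb field at $z$. Since $\Om$ is connected, the resulting vector field has flux $\omega$ at infinity. Its jumps all have one sign, and the divergence theorem gives (\ref{main}). Recording births and deaths in this way is the idea of persistence \cite{ELZ}, and integrating over critical points by means of the normal map goes back to Chern and Lashof \cite{CL}.

Section \ref{convex} reviews the classical method. In Section \ref{general} we prove a finer inequality, which is an equality for all convex bodies and contains Theorem \ref{mainthm}. Section \ref{eigen} proves Corollary \ref{robin} and extends Hersch's inequality to nonconvex holes in $\R^3$. Section \ref{capacity} removes convexity from Szeg\"o's capacity estimate.

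\section{Parallel surfaces of convex bodies} \label{convex}

Let $\sigma_k$ be the $k$-th elementary symmetric function, and write $\kappa + y$ for the vector $(\kappa_1 + y, \dots, \kappa_n + y)$. The normal map of a body,
$$
\Phi : \S \times (0,\infty) \to \R^{n+1}, \qquad \Phi(x,s) = x + s \nu(x),
$$
has Jacobian
\begin{equation} \label{jac}
J(x,s) = \prod_{i=1}^n (1 + s \kappa_i) = s^n \sigma_n (\kappa + 1/s) .
\end{equation}
If $\Om$ is convex, then $\Phi(\cdot, t)$ maps $\S$ bijectively onto $\S_t$, and $\int_\S \sigma_n(\kappa) \, d\mu = \omega$. This gives Steiner's formula
\begin{equation} \label{steiner}
|\S_t| = \int_\S J(x,t) \, d\mu = \sum_{k=0}^{n-1} t^k \int_\S \sigma_k(\kappa) \, d\mu + \omega t^n .
\end{equation}
For a general body, the first equality holds when $t$ is small.

The method of parallels \cite{PS} uses test functions $u = f \circ d$. Since $|\nabla d| = 1$ almost everywhere outside $\Om$, the co-area formula gives
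\begin{equation} \label{coarea}
\int_{\R^{n+1} \setminus \Om} F(d) = \int_0^\infty F(t) \, |\S_t| \, dt
\end{equation}
for every body and every $F \geq 0$. So an upper bound for $|\S_t|$ is all that the method requires.

For the cases of equality we argue, as in \cite{BM}, that the test function must solve the Euler--Lagrange equation. The following observation then applies.

\begin{prop} \label{rigid}
Let $\Om$ be a body with smooth connected boundary, and let $f$ be smooth near $0$ with $f^\prime(0) \neq 0$. If $u = f \circ d$ satisfies $\triangle u + \lambda u = 0$ outside $\Om$ near $\S$, for some constant $\lambda$, then $\Om$ is a ball, and
$$
H = - \frac{f^{\prime\prime}(0) + \lambda f(0)}{f^\prime(0)} .
$$
\end{prop}

\pf Near $\S$ we have $\triangle u = f^{\prime\prime}(d) + f^\prime(d) \triangle d$, and $\triangle d = H$ on $\S$. This gives the formula. As $H$ is constant, $\S$ is a sphere by Alexandrov's theorem. \stop

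\section{Parallel surfaces of connected bodies} \label{general}

We begin with two standard facts from Morse theory on a manifold with boundary (see \cite{GM}). Suppose that $\S$ is smooth, and let $G$ be a continuous function on $\Om$ which is smooth near $G^{-1}[a,b]$. All sublevel sets are taken in $\Om$. Call $x$ a {\em critical point} of $G$ if $\nabla G(x) = 0$, or if $x \in \S$ and $\nabla G(x)$ is a negative multiple of $\nu(x)$.

\begin{enumerate}
\item[(M1)] If $[a,b]$ contains no critical value, then the inclusion $\{ G \leq a \} \subset \{ G \leq b \}$ is a homotopy equivalence. So are the inclusions
$$
\{ G \leq a \} \subset \{ \tilde{G} \leq c \} \subset \{ G \leq b \} ,
$$
if $a<c<b$ and $\tilde{G}$ is close enough to $G$, uniformly on $\Om$ and in $C^1$ on $G^{-1}[a,b]$.

\item[(M2)] Suppose that $G^{-1}[a,b]$ contains exactly one critical point $x$, that $a<G(x)<b$ and $\nabla G(x) \neq 0$, and that the Hessian of $G|_\S$ at $x$ is nondegenerate of index $k$. Then, up to homotopy, $\{ G \leq b \}$ is $\{ G \leq a \}$ with a $k$-cell attached.
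\end{enumerate}

For (M1), one flows along a vector field which points into $\Om$ on $\S$ and strictly decreases $G$ on $G^{-1}[a,b]$. Such a field exists by a partition of unity, and it also decreases $\tilde{G}$.

\begin{df}
For $p \in \R^n$ with entries ordered as $p_1 \leq \dots \leq p_n$, set
$$
q(p) = \sigma_{n-1}(p)_+ \ \ \mathrm{if} \ p_2 \geq 0, \qquad q(p) = 0 \ \ \mathrm{if} \ p_2 < 0 .
$$
\end{df}

The function $q$ is continuous, because $\sigma_{n-1}(p) = p_1 p_3 \cdots p_n \leq 0$ when $p_2 = 0$.

\begin{thm} \label{gthm}
For every body $\Om \subset \R^{n+1}$ and every $t>0$,
\begin{equation} \label{fine}
|\S_t| \leq \omega t^n + t^n \int_\S \int_0^{1/t} q(\kappa + y) \,\, dy \, d\mu .
\end{equation}
Equality holds if $\Om$ is convex.
\end{thm}

\pf If $\Om$ is convex, then $q(\kappa + y) = \frac{d}{dy} \sigma_n(\kappa + y)$ for $y \geq 0$. The right side of (\ref{fine}) is then the polynomial in (\ref{steiner}), so equality holds. We prove the inequality in five steps.

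\vh

\noindent {\bf Step 1} {\em Reduction to algebraic bodies.}

Approximate a defining function of $\Om$ by polynomials, in $C^2$ on a large ball. This produces semialgebraic bodies $\Om_j$ whose boundaries are real analytic and converge to $\S$ in $C^2$. Their distance functions $d_j$ converge uniformly to $d$.

The set $\{ d = t \}$ has Lebesgue measure zero. Hence $\{ d_j \leq t_j \} \to \{ d \leq t \}$ in measure whenever $t_j \to t$. Perimeter is lower semicontinuous under this convergence, and the right side of (\ref{fine}) is continuous. We may therefore assume that $\Om$ is semialgebraic with analytic boundary, and we may exclude finitely many values of $t$.

We use the following facts about semialgebraic sets and maps \cite{BCR}. Taking closures or images does not raise dimension. A set of dimension at most $n$ is a smooth $n$-manifold outside a subset of dimension less than $n$. The finite fibers of a map have bounded cardinality. If the domain of a map has dimension at most $n$, then the points whose fiber has dimension at least $k$ form a set of dimension at most $n-k$.

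For $z \in \R^{n+1}$, let
$$
f_z(x) = |x - z|, \qquad X_\rho(z) = \{ x \in \Om : f_z(x) \leq \rho \} .
$$
The critical points of $f_z$ with value $s>0$ are the points $x \in \S$ with $\Phi(x,s) = z$. At such a point, the Hessian of $f_z|_\S$ has eigenvalues $\kappa_i + 1/s$. From now on, only positive critical values are considered.

Let $\B$ be the closure of the set of $z$ for which $f_z$ has a degenerate critical point, or two critical points with the same value. The degenerate points are the zeros of $J$. They form a set of dimension at most $n$, since $J(x, \cdot)$ is a nonzero polynomial. A nondegenerate critical point continues to a smooth branch $(x(z), s(z))$, with
\begin{equation} \label{grad}
\nabla s = \frac{z - x}{s} = \nu(x) .
\end{equation}
So where two different branches have the same value, their gradients differ. It follows that $\dim \B \leq n$. Also $\dim \Phi^{-1}(\B) \leq n$, because $\Phi$ is a local diffeomorphism on a dense open set.

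An infinite fiber of $\Phi$ contains a curve of degenerate points, and so lies over $\B$. Hence the points with infinite fiber form a set of dimension at most $n-1$. Moreover, for all but finitely many $t$, the set $\Phi^{-1}(\B) \cap \{ s = t \}$ has dimension at most $n-1$. Fix such a $t$, and put
$$
P = \Phi(\S \times \{ t \}), \qquad W = \B \cup P .
$$
Then $\S_t \subset P$. There is a closed semialgebraic set $W^\prime \subset W$ of dimension at most $n-1$ with these properties: $W^\prime$ contains $\B \cap P$, it contains all points with infinite fiber, and $W \setminus W^\prime$ is a smooth hypersurface.

\vh

\noindent {\bf Step 2} {\em The vector field.}

For $\rho \geq t$, define
$$
b(z,\rho) = \mbox{the number of components of $X_\rho(z)$ disjoint from $X_t(z)$.}
$$
Let $z \notin W$. For a critical point $x$ of $f_z$ with value $s>t$, let $\ep(z,x)$ be the jump of $b(z,\rho)$ as $\rho$ increases through $s$. By (M2), $\ep = 1$ at index $0$, $\ep \in \{ 0, -1 \}$ at index $1$, and $\ep = 0$ at higher index. In view of (\ref{jac}),
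\begin{equation} \label{used}
\ep \neq 0 \ \ \Longrightarrow \ \ \ep = \mathrm{sign}\, J \ \ \mathrm{and} \ \ \sigma_{n-1}(\kappa + 1/s) \leq q(\kappa + 1/s) .
\end{equation}
Summing over the critical points with value greater than $t$, we define
\begin{equation} \label{defY}
Y(z) = \sum_x \ep(z,x) \, \frac{z - x}{|z - x|^{n+1}} = \sum_x \ep(z,x) \, s^{-n} \nu(x) .
\end{equation}

The number of terms is bounded, so $Y$ is bounded. The map $\Phi$ is proper on $\S \times [t,\infty)$. Hence, near a point outside $W$, the terms of (\ref{defY}) come from finitely many smooth branches. On each of them $\ep$ is constant, by (M1). Thus $Y$ is smooth outside $W$.

When $|z|$ is large, $X_t(z)$ is empty. Since $\Om$ is connected, $b(z, \cdot)$ then starts at $0$ and ends at $1$, so $\sum_x \ep(z,x) = 1$. Therefore
\begin{equation} \label{infty}
Y(z) = \frac{z}{|z|^{n+1}} + O \left( |z|^{-n-1} \right) \quad \mathrm{as} \ z \to \infty .
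\end{equation}

On a branch, the field $s^{-n} \nu$ is the image of $s^{-n} \partial_s$ under $\Phi$. By (\ref{jac}), its divergence is
$$
J^{-1} \partial_s ( s^{-n} J ) = - J^{-1} s^{-2} \sigma_{n-1}(\kappa + 1/s) .
$$
Let $\dv Y$ denote the classical divergence on $\R^{n+1} \setminus W$. The area formula for $\Phi$ shows that it is integrable. Using (\ref{used}) and substituting $y = 1/s$, we obtain
\begin{eqnarray} \label{smooth}
- \int_{\R^{n+1}} \dv Y & = & \iint_{\{ s>t, \ \ep \neq 0 \}} s^{-2} \sigma_{n-1}(\kappa + 1/s) \, ds \, d\mu \nonumber \\
& \leq & \int_\S \int_0^{1/t} q(\kappa + y) \, dy \, d\mu .
\end{eqnarray}

It remains to find the sign of the jump of $Y$ across $W$. Let $z_0 \in W \setminus W^\prime$, let $e$ be a unit normal to $W$ at $z_0$, and put $z^\pm = z_0 \pm \tau e$. These points lie outside $W$ for small $\tau>0$. The quantity
$$
j(z_0) = \liminf_{\tau \to 0+} \, \langle Y(z^+) - Y(z^-), e \rangle
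$$
does not depend on the choice of $e$. In the next two steps we show that
\begin{equation} \label{jump}
j \geq 0 \ \ \mathrm{on} \ W \setminus W^\prime, \qquad j \geq t^{-n} \ \ \mathrm{on} \ \S_t \setminus W^\prime .
\end{equation}
There we write $f = f_{z_0}$ and $X_\rho = X_\rho(z_0)$.

\vh

\noindent {\bf Step 3} {\em The jump at $z_0 \in P \setminus W^\prime$.}

Here $z_0 \notin \B$, so the critical points of $f$ are nondegenerate and have distinct values. Exactly one of them, $x_0$, has value $t$. By (\ref{grad}) we may take $e = \nu(x_0)$, and then $x_0$ is a critical point of $f_{z^\pm}$ with value $t \pm \tau$. Let $x_1, \dots, x_m$ be the critical points of $f$ with values $s_1, \dots, s_m > t$. Let $\ep_a^\pm$ be the value of $\ep$ at $z^\pm$ on the branch through $x_a$.

Choose $\delta \in (0,t)$ so that $t$ is the only critical value of $f$ in $[t - \delta, t + \delta]$. For small $\tau$, the function $f_{z^+}$ has no critical value in $[t - \delta, t]$, and $f_{z^-}$ has none in $[t, t + \delta]$. Let $\rho \geq t + \delta$ be a regular value of $f$. By (M1), for small $\tau$, the number $b(z^+,\rho)$ counts the components of $X_\rho$ disjoint from $X_{t - \delta}$, while $b(z^-,\rho)$ counts those disjoint from $X_{t + \delta}$. Their difference is
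$$
D(\rho) = \mbox{the number of components of $X_\rho$ meeting $X_{t + \delta}$ but not $X_{t - \delta}$.}
$$

The function $D$ is nonincreasing on $[t + \delta, \infty)$, because a component counted at one level contains a component counted at each lower level. Since $b(z^-, t + \delta) = 0$, we conclude that
$$
\ep_0^+ = D(t + \delta), \qquad \ep_a^+ \leq \ep_a^- \ \ (a \geq 1), \qquad \sum_{a=1}^m (\ep_a^- - \ep_a^+) = D(t + \delta) - D(\infty) .
$$
The point $x_0$ does not contribute to $Y(z^-)$, and $s_a^{-n} \langle \nu(x_a), e \rangle \leq t^{-n}$ for $a \geq 1$. Therefore
$$
j(z_0) \geq t^{-n} D(t + \delta) - t^{-n} \left( D(t + \delta) - D(\infty) \right) = t^{-n} D(\infty) \geq 0 .
$$
If $z_0 \in \S_t$, then $X_{t - \delta}$ is empty and $D(\infty) = 1$.

\vh

\noindent {\bf Step 4} {\em The jump at $z_0 \in \B \setminus W^\prime$.}

Here $f$ has finitely many critical points, possibly degenerate, and $t$ is not a critical value. As $\tau \to 0$, the critical points of $f_{z^\pm}$ with value greater than $t$ accumulate only at critical points of $f$ with value greater than $t$.

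Fix a critical value $s>t$ of $f$. Let $x_1, \dots, x_m$ be the critical points with this value, and put $c_a = \langle \nu(x_a), e \rangle$. Let $\ep_a^\pm$ be the sum of $\ep(z^\pm, x)$ over the critical points $x$ of $f_{z^\pm}$ near $x_a$. These points contribute
$$
s^{-n} \sum_a (\ep_a^+ - \ep_a^-) c_a + o(1)
$$
to $\langle Y(z^+) - Y(z^-), e \rangle$. So it suffices to prove that, for small $\tau$,
\begin{equation} \label{goal}
\sum_a (\ep_a^+ - \ep_a^-) c_a \geq 0 .
\end{equation}

Choose $\delta < \min \{ t, s - t \} / 4$ so that $f$ has no critical value in $[t - \delta, t + \delta]$, and none other than $s$ in $[s - \delta, s + \delta]$. For a compact set $U \supset X_{t - \delta}$, let $\beta(U)$ be the number of its components disjoint from $X_{t - \delta}$. Put $\beta_0 = \beta(X_{s - \delta})$ and $\beta_1 = \beta(X_{s + \delta})$. By (M1), for small $\tau$ we have $b(z^\pm, \rho) = \beta(X_\rho(z^\pm))$ for all $\rho \geq t$, and
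\begin{equation} \label{total}
\sum_a \ep_a^+ = \sum_a \ep_a^- = \beta_1 - \beta_0 .
\end{equation}

We need an observation about perturbations of $f$. Let $G_\tau$ converge uniformly to $f$. Suppose that on $\{ f \geq t/2 \}$ it is smooth and has an expansion
$$
G_\tau = f + \tau w + O(\tau^2) \quad \mathrm{in} \ C^1 .
$$
A critical point $x$ of $G_\tau$ with value in $[s - \delta, s + \delta]$ lies on $\S$, within $o(1)$ of some $x_a$, and satisfies $|\nabla^\S f(x)| = O(\tau)$. Since $f|_\S$ is analytic near $x_a$, the \L ojasiewicz inequality (see \cite{BiMi}) gives $|f - s|^\theta \leq C |\nabla^\S f|$ there, for some $\theta \in (0,1)$. Hence $f(x) - s = o(\tau)$, and
\begin{equation} \label{values}
G_\tau(x) = s + \tau w(x_a) + o(\tau) .
\end{equation}
If no $w(x_a)$ vanishes, it follows that $s$ is a regular value of $G_\tau$ for small $\tau$. If two perturbations have the same signs of $w(x_1), \dots, w(x_m)$, this holds uniformly for all their convex combinations. By (M1), we conclude:
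\begin{quote}
$(*)$ \ For small $\tau$, the number $\beta(\{ G_\tau \leq s \})$ is determined by the signs of $w(x_1), \dots, w(x_m)$, provided none of these values is zero.
\end{quote}

Now fix a number $\gamma$ different from all $c_a$. Take smooth functions $\chi_a \geq 0$ with $\chi_a(x_a) = 1$ and with small disjoint supports. Set
$$
w = \sum_a \mathrm{sign}(c_a - \gamma) \, \chi_a, \qquad U = \{ f + \tau w \leq s \}, \qquad V = \{ f - \tau w \leq s \} .
$$
We have $f_{z^\pm} = f \pm \tau c + O(\tau^2)$, where $c(x) = \langle z_0 - x, e \rangle / |z_0 - x|$ and so $c(x_a) = c_a$. By $(*)$ we may compare $f + \tau w$ with $f_{z^+} - \tau \gamma$, and $f - \tau w$ with $f_{z^-} + \tau \gamma$. Using (\ref{values}) and (\ref{total}), we find
\begin{eqnarray}
\beta(U) & = & b(z^+, s + \tau \gamma) \ = \ \beta_1 - \sum_{c_a > \gamma} \ep_a^+ , \label{bU} \\
\beta(V) & = & b(z^-, s - \tau \gamma) \ = \ \beta_0 + \sum_{c_a > \gamma} \ep_a^- . \label{bV}
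\end{eqnarray}
The function $|w| = \sum \chi_a$ is smooth, and
$$
U \cup V = \{ f - \tau |w| \leq s \}, \qquad U \cap V = \{ f + \tau |w| \leq s \} .
$$
Comparing with $f - \tau$ and $f + \tau$, we get $\beta(U \cup V) = \beta_1$ and $\beta(U \cap V) = \beta_0$. We claim that
\begin{equation} \label{mv}
\beta(U) + \beta(V) \leq \beta(U \cup V) + \beta(U \cap V) .
\end{equation}

To see this, collapse $X_{t - \delta}$ to a point, or adjoin an isolated point if $X_{t - \delta}$ is empty. Each of the four sets then has $\beta + 1$ components. Form a graph whose vertices are the components of $U$ and the components of $V$. Each component of $U \cap V$ gives an edge, joining the two vertices that contain it. The components of this graph correspond to those of $U \cup V$. In any finite graph, the number of vertices is at most the number of edges plus the number of components. This proves (\ref{mv}).

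By (\ref{bU}), (\ref{bV}) and (\ref{mv}),
$$
\sum_{c_a > \gamma} (\ep_a^+ - \ep_a^-) \geq 0 .
$$
Only finitely many index sets $\{ a : c_a > \gamma \}$ occur, so for small $\tau$ this holds for all $\gamma$ at once. Integrating over $\gamma \in (-1,1)$ gives $\sum_a (\ep_a^+ - \ep_a^-)(c_a + 1) \geq 0$. By (\ref{total}), this is (\ref{goal}). The proof of (\ref{jump}) is complete.

\vh

\noindent {\bf Step 5} {\em The divergence theorem.}

Let $\eta \geq 0$ be a Lipschitz function with compact support disjoint from $W^\prime$. Apply the divergence theorem to $\eta Y$ outside the $\tau$-neighborhood of $W$, and let $\tau \to 0$. Since $Y$ is bounded and $\dv Y$ is integrable, Fatou's lemma and (\ref{jump}) give
\begin{equation} \label{weak}
- \int_{\R^{n+1}} \langle Y, \nabla \eta \rangle \geq \int_{\R^{n+1}} \eta \, \dv Y + t^{-n} \int_{\S_t} \eta \, d\mathcal{H}^n .
\end{equation}

The condition that the support avoid $W^\prime$ can be dropped. Indeed, $\mathcal{H}^n(W^\prime) = 0$, so any compact part of $W^\prime$ is covered by finitely many balls whose radii have $\sum r_i^n$ arbitrarily small. Cutting $\eta$ off on these balls changes the left side of (\ref{weak}) by $O(\sum r_i^n)$, and the right side converges.

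Finally take $\eta(z) = \zeta(|z|/L)$, where $\zeta \geq 0$ has compact support and equals $1$ near $0$. As $L \to \infty$, the left side of (\ref{weak}) tends to $\omega$, by (\ref{infty}). Hence
$$
t^{-n} \mathcal{H}^n(\S_t) \leq \omega - \int_{\R^{n+1}} \dv Y .
$$
Since $|\S_t| \leq \mathcal{H}^n(\S_t)$, the inequality (\ref{fine}) now follows from (\ref{smooth}). \stop

\vh

To pass from Theorem \ref{gthm} to Theorem \ref{mainthm}, we bound $q$ in terms of the trace.

\begin{prop} \label{trace}
If $\bar{p}$ is the mean of the entries of $p \in \R^n$, then $q(p) \leq n \, \bar{p}_+^{\, n-1}$.
\end{prop}

\pf If $p_1 \geq 0$, this is Maclaurin's inequality. If $p_2<0$, there is nothing to prove. Suppose that $p_1 < 0 \leq p_2$, and let $p^\prime = (p_3, \dots, p_n)$. With the convention $\sigma_{-1} = 0$,
$$
\sigma_{n-1}(p) = (p_1 + p_2) \, \sigma_{n-2}(p^\prime) + p_1 p_2 \, \sigma_{n-3}(p^\prime) \leq (p_1 + p_2) \, \sigma_{n-2}(p^\prime) .
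$$
If $p_1 + p_2 \leq 0$, then $q(p) = 0$. Otherwise the right side is $\sigma_{n-1}(0, p_1 + p_2, p^\prime)$. This vector has nonnegative entries and mean $\bar{p}$, so Maclaurin's inequality applies again. \stop

\vh

\noindent {\em Proof of Theorem \ref{mainthm} and Corollary \ref{maincor}}: By Proposition \ref{trace},
$$
t^n \int_0^{1/t} q(\kappa + y) \, dy \leq t^n \int_0^{1/t} n (h + y)_+^{n-1} \, dy = (1 + th)_+^n - (th)_+^n .
$$
So (\ref{fine}) implies (\ref{main}). The last expression is at most $1$ where $h<0$. Expanding it where $h \geq 0$ gives (\ref{poly}), whose case $n=2$ is (\ref{three}). Equality in (\ref{three}) for convex bodies is (\ref{steiner}).

Now let $n \geq 3$, and suppose that equality holds in (\ref{main}) for all $t$. For small $t$ both sides are polynomials. Their coefficients of $t^2$ give
$$
\int_\S \sigma_2(\kappa) \, d\mu = \binom{n}{2} \int_\S h^2 \, d\mu .
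$$
Since $\binom{n}{2} h^2 - \sigma_2(\kappa) = \frac12 \sum (\kappa_i - h)^2$, the surface $\S$ is umbilic, and its components are spheres. Conversely, let $\Om$ be a ball of radius $R$ with round cavities of radii $r_i$. Then both sides of (\ref{main}) equal $\omega (R + t)^n + \omega \sum (r_i - t)_+^n$. \stop

\vh

\noindent {\bf Remark}: Inner parallel surfaces are covered as well. Let $K$ be a body with connected boundary. Apply (\ref{main}) to the closure of $B_R \setminus K$, with $R$ large, and cancel $\omega (R + t)^n$ from both sides. In $\R^3$, this shows that the surface inside $K$ at distance $t$ from $\partial K$ has area at most $|\partial K| + t \int_{\partial K} (-H)_+ \, d\mu$.

\section{Estimates of eigenvalues} \label{eigen}

We now transplant radial eigenfunctions along the parallel surfaces, beginning with the exterior problem.

\vh

\noindent {\em Proof of Corollary \ref{robin}}: By H\"older's inequality and (\ref{robinhyp}), the mean value of $h_+^k$ is at most $R^{-k}$ for $1 \leq k \leq n-1$. Also $\omega \leq |\S| R^{-n}$. Hence (\ref{poly}) gives
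\begin{equation} \label{ratio}
|\S_t| \leq |\S| \, (1 + t/R)^n .
\end{equation}

Test functions supported in large balls far from $\Om$ show that $\lambda(\Om) \leq 0$. So we may assume that $\lambda(B_R) = -\xi^2 < 0$. This is then an eigenvalue, with a positive, radial, exponentially decaying eigenfunction $f(|z| - R)$. It satisfies $f^\prime(0) = -\alpha f(0)$ and
$$
\int_0^\infty \left( (f^\prime)^2 + \xi^2 f^2 \right) (1 + t/R)^n \, dt = \alpha f(0)^2 .
$$
For $u = f \circ d$, it follows from (\ref{coarea}) and (\ref{ratio}) that
$$
\int_{\R^{n+1} \setminus \Om} \left( |\nabla u|^2 + \xi^2 u^2 \right) \leq \alpha f(0)^2 |\S| = \alpha \int_\S u^2 \, d\mu .
$$
Thus $\lambda(\Om) \leq -\xi^2$. If equality holds, then $u$ is a minimizer, and $\triangle u = \xi^2 u$. By Proposition \ref{rigid}, $\Om$ is a ball with $H = n/R$. \stop

\vh

Next, let $D \subset \R^3$ be a bounded connected open set with smooth boundary which contains a body $\Om$. Define
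$$
\Lambda(\Om, D) = \inf \left\{ \int_{D \setminus \Om} |\nabla u|^2 \ : \ u|_\S = 0, \ \int_{D \setminus \Om} u^2 = 1 \right\} .
$$
This is the first eigenvalue with a Dirichlet condition on the hole and a Neumann condition on $\partial D$. In the plane, Hersch \cite{Hersch} showed that the annulus maximizes it for given area and given perimeter of the hole. In higher dimensions the corresponding result was known for convex holes \cite{DP}, \cite{AG}. With Corollary \ref{maincor}, Hersch's test function applies to holes of any shape.

\begin{thm} \label{hersch}
Let $\Om \subset D \subset \R^3$ be as above, with $\S$ smooth and connected. Suppose that
\begin{equation} \label{herschhyp}
|\S| \leq 4 \pi r^2, \qquad \int_\S H_+ \, d\mu \leq 8 \pi r .
\end{equation}
Let $\Lambda_0$ be the corresponding eigenvalue of the spherical shell with inner radius $r$ and the same volume as $D \setminus \Om$. Then
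$$
\Lambda(\Om, D) \leq \Lambda_0 ,
$$
and equality holds exactly when $D \setminus \Om$ is such a shell.
\end{thm}

\pf Put $S(t) = 4 \pi (r + t)^2$. By (\ref{three}), $|\S_t| \leq S(t)$. Let $r + T$ be the outer radius of the shell, and let $f(|z| - r)$ be its positive eigenfunction. Then
$$
(S f^\prime)^\prime = - \Lambda_0 S f, \qquad f(0) = 0, \qquad f^\prime(T) = 0,
$$
so $f^\prime > 0$ on $[0,T)$. Extend $f$ by the constant $f(T)$ for $t>T$, and let $u = f \circ d$. By (\ref{coarea}),
\begin{eqnarray}
\int_{D \setminus \Om} |\nabla u|^2 & \leq & \int_0^T (f^\prime)^2 S \, dt \ = \ \Lambda_0 \int_0^T f^2 S \, dt , \label{num} \\
\int_{D \setminus \Om} \left( f(T)^2 - u^2 \right) & \leq & \int_0^T \left( f(T)^2 - f^2 \right) S \, dt . \label{den}
\end{eqnarray}
The volume of $D \setminus \Om$ is $\int_0^T S \, dt$. So (\ref{den}) says that $\int_{D \setminus \Om} u^2 \geq \int_0^T f^2 S \, dt$, and the inequality follows.

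If equality holds, then $u$ is an eigenfunction, and $\Om$ is a ball of radius $r$ by Proposition \ref{rigid}. Equality in (\ref{num}) shows that $D$ contains almost every point of the shell $\{ 0<d<T \}$. Since the volumes agree and $\partial D$ is smooth, $D \setminus \Om$ is this shell. \stop

\vh

\noindent {\bf Remark}: In $\R^3$, the Minkowski inequality (\ref{mink}) reduces each pair of hypotheses to a single one. It shows that (\ref{herschhyp}) holds with $8 \pi r = \int_\S |H| \, d\mu$, and that (\ref{robinhyp}) holds with $2/R$ equal to the mean value of $|H|$.

\section{Application to capacity} \label{capacity}

We close with the classical estimate recalled in \cite{BM}. The capacity $C(\S)$ of the boundary of a body in $\R^3$ is the infimum of $\frac{1}{4\pi} \int_{\R^3 \setminus \Om} |\nabla u|^2$, over functions that vanish on $\S$ and tend to $1$ at infinity. Set
$$
a = \sqrt{\frac{|\S|}{4 \pi}}, \qquad \vartheta = \frac{1}{8 \pi a} \int_\S H_+ \, d\mu .
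$$

\noindent {\bf Theorem} (Szeg\"o, see \cite{PS})
{\em If $\Om \subset \R^3$ is convex and $\vartheta = \cosh \ell$, then}
$$
C(\S) \leq a \, \frac{\sinh \ell}{\ell} .
$$

Corollary \ref{maincor} shows that connectedness is enough.

\begin{thm} \label{szego}
Let $\Om \subset \R^3$ be a body with smooth connected boundary. Then
\begin{equation} \label{cap}
C(\S) \leq a \left( \int_0^\infty \frac{ds}{1 + 2 \vartheta s + s^2} \right)^{-1} ,
\end{equation}
with equality exactly for balls. If $\vartheta = \cosh \ell$, the right side equals $a \sinh \ell / \ell$.
\end{thm}

\noindent {\bf Remark}: The Euclidean estimate of \cite{BM} is $C(\S) \leq a (1 + \cosh L)/2$, where $\cosh^2 L = \frac{1}{16 \pi} \int_\S H^2 \, d\mu$. By the Cauchy--Schwarz inequality, $\vartheta \leq \cosh L$. The right side of (\ref{cap}) increases with $\vartheta$, and $\sinh L / L \leq (1 + \cosh L)/2$. So (\ref{cap}) is the stronger bound.

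\vh

\pf Let $S(t) = a^2 + 2 \vartheta a t + t^2$, so that (\ref{three}) reads $|\S_t| \leq 4 \pi S(t)$. Put
$$
I = \int_0^\infty \frac{dt}{S(t)}, \qquad f(t) = \frac{1}{I} \int_0^t \frac{ds}{S(s)} .
$$
The function $u = f \circ d$ is admissible, and (\ref{coarea}) gives
$$
C(\S) \leq \int_0^\infty (f^\prime)^2 S \, dt = \frac{1}{I} .
$$
After the substitution $t = a s$, this is (\ref{cap}). If equality holds, then $u$ is harmonic, and $\Om$ is a ball by Proposition \ref{rigid}. For a ball, $\vartheta = 1$ and both sides equal $a$. \stop

\end{document}
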